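\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{block}[equation]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Schauder bases and strong factorization]
{Schauder bases of mv-algebras and strong factorization in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schauder basis of an mv-algebra determines a finite open cover of the
prime spectrum, and the axiom of mv-chains gives an elementary way of
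refining it. Whether two bases can always be refined in this way to the
same basis is a form of Oda's strong factorization conjecture.
\emph{We prove that two regular fans of dimension at most three with the
same support have a common refinement that is reached from each of them
by regular bisections of edges.} This answers the question for finitely
presented mv-algebras of dimension at most two, and proves Oda's
conjecture for toric threefolds. Together with Cutkosky's
toroidalization theorem, it gives the strong factorization of birational
maps between nonsingular projective threefolds in characteristic zero.
\end{abstract}

\maketitle

{\sc preface}

The proof of the main theorem uses only linear algebra over the
integers, and is given in full. A reader interested in geometry alone
can omit \ref{mvfacts} and section \ref{schauder}. For the applications
we rely on \cite{COM} and \cite{Mu2} for mv-algebras, on \cite{O2} for
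toric varieties, and on \cite{KKMS} for toroidal embeddings.

\tableofcontents

{\sc introduction.}

Dubuc and Poveda \cite{DP} recover every mv-algebra from a sheaf of
mv-chains on its prime spectrum. For a free algebra they match the
finite open covers of the spectrum with the decompositions of the cube
into rational polyhedra, and so read McNaughton's theorem as a gluing
statement. The basic covers come from the axiom of mv-chains,
``$x\ominus y=0$ or $y\ominus x=0$''. Here we ask whether two
decompositions can be reconciled by applying this axiom to their
generators.

The relevant decompositions are the unimodular triangulations. Each has
a canonical set of generators, its Schauder basis, used by Mundici
\cite{Mu1} to prove McNaughton's theorem and by Panti \cite{Pa} to prove
Chang's completeness theorem. The existence of such a basis
characterizes finite presentability \cite{CM}. Applied to two overlapping
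members $g,h$ of a basis, the axiom replaces them by
$$
g\ominus h,\qquad g\wedge h,\qquad h\ominus g ,
$$
and the result is again a basis. \emph{Can any two bases be carried to
the same basis by such moves?}

In the language of fans the move is the regular star subdivision of a
two-dimensional cone. If cones of every dimension may be subdivided, the
question is the strong factorization conjecture of Oda and Miyake
\cite{O1}, \cite{O2}. This is in turn the toric case of a question that
goes back to Hironaka \cite{Hi}: is every birational map between
nonsingular projective varieties a sequence of blow-ups followed by a
sequence of blow-downs, all with nonsingular centers? Both statements
are classical for surfaces. To our knowledge both have been open for
threefolds.

The closest earlier results each relax one requirement. De Concini and
Procesi \cite{DCP} obtain a common refinement by moves on one side only.
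The weak conjecture, in which moves and inverse moves may alternate, was
proved by Danilov \cite{Da} for threefolds and by Morelli \cite{Mo} and
W{\l}odarczyk \cite{W} in general; see \cite{AKMW} for arbitrary
varieties. The argument for the strong conjecture in \cite{Mo} has a gap
\cite{Ma}. Christensen \cite{Ch} and Karu \cite{Ka} proved the local
version, along a single valuation. Da Silva and Karu \cite{DK} proposed
an algorithm for the global problem and conjectured that it terminates.
Adiprasito and Pak \cite{AP} proved the weighted version, in which the
intermediate fans need not be regular.

Our main result is that \emph{two regular fans of dimension at most three
with the same support can be carried to the same fan by regular
bisections of edges} (theorem \ref{main}). We do not settle the
conjecture in higher dimensions.

Section \ref{background} fixes the language. In section \ref{weights} we
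project a fan along a lattice vector $v$. Each edge acquires a
\emph{weight}, which is its determinant with $v$, and a \emph{length},
which is the angle of its projection. Bisecting a longest edge never
raises the maximal weight. Projection along a vector is the setting of
Morelli's cobordisms \cite{Mo}, and longest-edge bisection is a familiar
device in mesh refinement \cite{R}.

Section \ref{theorem} deduces the main theorem from three lemmas, by
induction on the maximal weight. An edge of large weight cannot be
removed by subdividing. Instead we reproduce it in the other fan, make
the triangles around it agree, and set those triangles aside.

Section \ref{ladders} treats weight one and proves the \emph{ladder
lemma}. The ladders are a regular counterpart of the stripes of
\cite{AP}. Sections \ref{matchingsec} and \ref{peelingsec} contain the
inductive step. The \emph{matching lemma} gives the two fans the same
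edges of maximal weight, and the \emph{peeling lemma} disposes of these
edges one at a time.

Section \ref{schauder} returns to mv-algebras. Section \ref{strong}
proves Oda's conjecture for toric threefolds, also in the form that
leaves the common open set untouched. It then obtains strong
factorization for all nonsingular projective threefolds in
characteristic zero, by a reduction due to Cutkosky \cite{Cu}. An
appendix supplies proofs of the two classical facts on fans that we use.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background, terminology and notation}\label{background}

\begin{block}{\bf Fans}\label{fans}\end{block}
\begin{enumerate}
\item All cones and fans in this paper are regular. A \emph{cone} is the
set of nonnegative real combinations of vectors $a_1,\dots,a_r$ that form
part of a basis of $\Z^n$. These vectors are its \emph{vertices}, and $r$
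is its dimension. Cones of dimension $2$ and $3$ are called \emph{edges}
and \emph{triangles}, and are written $ab$ and $abc$.

\item A \emph{fan} $\Delta$ is a finite set of cones, closed under taking
faces, in which any two cones meet in a common face. Its \emph{support}
$|\Delta|$ is their union. A cone of $\Delta$ contained in the support of
a subfan belongs to that subfan.

\item A fan $\Delta'$ \emph{subdivides} $\Delta$ if
$|\Delta'|=|\Delta|$ and each cone of $\Delta'$ lies in a cone of
$\Delta$. Then, for $\sigma\in\Delta$, the cones of $\Delta'$ lying in
$\sigma$ form a fan $\Delta'|_\sigma$ with support $\sigma$.

\item\label{crossing} A \emph{form} is a linear function on $\R^n$ with
integer coefficients. It is \emph{primitive} if it maps $\Z^n$ onto $\Z$.
An edge \emph{crosses} a form $\varphi$ if $\varphi$ is positive at one
vertex and negative at the other. If no edge of $\Delta$ crosses
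$\varphi$, then each cone lies on one side of $\ker\varphi$ and meets
$\ker\varphi$ in a face. The same then holds in every subdivision of
$\Delta$.
\end{enumerate}

\begin{block}{\bf Blow-ups and bisections}\label{bisections}\end{block}
\begin{enumerate}
\item Let $\tau\in\Delta$ have vertices $a_1,\dots,a_r$, with $r\geq2$.
The \emph{blow-up} of $\Delta$ at $\tau$ replaces each cone containing
$\tau$ by the $r$ cones obtained by substituting $a_1+\dots+a_r$ for one
of the $a_i$, together with their faces. It is a fan subdividing
$\Delta$.

\item A \emph{bisection} is a blow-up at an edge $ab$. Put $m=a+b$. The
edges $am$ and $mb$ are the \emph{halves} of $ab$. A triangle $abc$ is
replaced by $amc$ and $mbc$, and the new edge $mc$ is called the
\emph{cut} in $abc$.

\item We write $\Delta\leq\Delta'$ if $\Delta'$ is obtained from $\Delta$
by finitely many bisections. Two fans $\Delta_1,\Delta_2$ are
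\emph{joinable} if $\Delta_1\leq\Sigma$ and $\Delta_2\leq\Sigma$ for some
$\Sigma$. To prove that two fans are joinable we are free to bisect each
of them first.

\item\label{extension} Let $\Lambda$ be a subfan of $\Delta$. A sequence
of bisections leading from $\Lambda$ to $\Lambda'$ can also be performed
in $\Delta$. Suppose that $\sigma\in\Delta$ has a face $\tau\in\Lambda$
containing all the edges of $\sigma$ that belong to $\Lambda$. Let $\rho$
be spanned by the remaining vertices of $\sigma$. Every bisected edge
lying in $\sigma$ lies in $\tau$, so $\sigma$ is subdivided into the cones
$\tau'+\rho$, with $\tau'\in\Lambda'|_\tau$, and their faces.
\emph{This subdivision depends only on $\Lambda'$}, and not on the
sequence of bisections.

\item\label{koenig} Suppose that all maximal cones of $\Delta$ are
triangles. By K\"onig's lemma, an infinite sequence of bisections of
$\Delta$ yields an infinite \emph{chain} of triangles
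$\sigma_0\supset\sigma_1\supset\cdots$. Here $\sigma_{i+1}$ arises from
$\sigma_i$ when one of its edges is bisected, by replacing one vertex of
that edge by the sum of the two.
\end{enumerate}

\begin{block}{\bf Two classical facts}\label{classical}\end{block}
Both are proved in the appendix.
\begin{enumerate}
\item\label{dcp} Given a fan $\Delta$ and finitely many forms, there is
$\Delta'\geq\Delta$ in which no edge crosses any of them. Consequently,
if $|\Delta_1|=|\Delta_2|$, some $\Delta_2'\geq\Delta_2$ subdivides
$\Delta_1$.

\item\label{farey} Every nontrivial subdivision of an edge $ab$ has $a+b$
as a vertex. Two fans of dimension at most $2$ with the same support are
joinable.
\end{enumerate}

\begin{block}{\bf Finitely presented mv-algebras}\label{mvfacts}\end{block}
For these facts see \cite[sections 2, 3 and 6]{DP} and \cite{Mu2}.
\begin{enumerate}
\item For a rational polyhedron $P\subset[0,1]^n$, let $\M(P)$ be the
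mv-algebra of restrictions to $P$ of McNaughton functions. Up to
isomorphism these are the finitely presented mv-algebras. In $\M(P)$ we
have $g\ominus h=\max(0,g-h)$.

\item\label{zhomeo} Every isomorphism $\M(Q)\to\M(P)$ is composition with
a \emph{$\Z$-homeomorphism} $P\to Q$. This is a homeomorphism which,
together with its inverse, has finitely many affine pieces, all with
integer coefficients. The \emph{dimension} of $\M(P)$ is that of $P$.

\item\label{spectrum} The prime spectrum $Z_A$ has the basic open sets
$W_f=\{\mathfrak p\mid f\in\mathfrak p\}$, $f\in A$. For $A=\M(P)$, the
assignment $W_f\mapsto f^{-1}(0)$ is an isomorphism from the lattice of
these sets to the lattice of rational subpolyhedra of $P$.

\item Let $P^\uparrow\subset\R^{n+1}$ consist of the nonnegative multiples
of the points of $P\times\{1\}$. Fans $\Delta$ with support $P^\uparrow$
correspond to unimodular triangulations of $P$. For a vertex $a$ of
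$\Delta$, the \emph{hat} $h_a$ is the function that is linear on each
cone, equal to $1$ at $a$, and equal to $0$ at the other vertices.
Restricted to $P\times\{1\}$, the hats form a generating set $H(\Delta)$
of $\M(P)$.

\item A \emph{Schauder basis} of $A$ is the image of some $H(\Delta)$
under some isomorphism $\M(P)\to A$.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights and shadows}\label{weights}

Fix a primitive vector $v\in\Z^3$ and a surjective homomorphism
$\pi:\Z^3\to\Z^2$ with kernel $\Z v$. We extend $\pi$ linearly to $\R^3$.

\begin{definition}
A \emph{$v$-fan} is a fan in $\R^3$ whose maximal cones are triangles and
whose support contains neither $v$ nor $-v$. We allow the empty fan.
\end{definition}

A subdivision of a $v$-fan is a $v$-fan. If $\sigma$ is a cone of a
$v$-fan, then $\sigma\cap\R v=\{0\}$. Hence $\pi(\sigma)$ is a convex
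sector of the plane containing no line. We call it the \emph{shadow} of
$\sigma$.

\begin{definition}
Let $ab$ be an edge of a $v$-fan. Its \emph{length} $\ell(ab)$ is the
angle of its shadow. Its \emph{weight} is the integer
\begin{equation}\label{sine}
w(ab)=|\det(a,b,v)|=|\det(\pi a,\pi b)|
=\|\pi a\|\,\|\pi b\|\sin\ell(ab).
\end{equation}
The edge is \emph{vertical} if its weight, or equivalently its length, is
zero. Otherwise \emph{the form of} $ab$ is the primitive form $\varphi$
that vanishes on $ab$ and is positive at $v$; it satisfies
$\varphi(v)=w(ab)$. The \emph{weight of a $v$-fan} is the largest weight
of its edges.
\end{definition}

An edge of a triangle is \emph{long} in that triangle if it has the same
shadow as the triangle. Every triangle has a long edge, and an edge that
is not long is strictly shorter than one that is.

\begin{proposition}\label{triangle}
Let $abc$ be a triangle of a $v$-fan. Write
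$v=\alpha a+\beta b+\gamma c$, and let $a^*,b^*,c^*$ be the basis dual to
$a,b,c$.
\begin{enumerate}
\item The integers $\alpha,\beta,\gamma$ have no common divisor. At least
one is positive and at least one is negative.
\item The weights of $bc$, $ac$, $ab$ are $|\alpha|$, $|\beta|$,
$|\gamma|$.
\item The edge $ab$ is long in $abc$ if and only if $\alpha\beta\geq0$.
\item If $ab$ is bisected, its halves have the same weight as $ab$. The
cut in $abc$ lies in the kernel of $a^*-b^*$ and has weight
$|\alpha-\beta|$. If $ab$ is long, this weight is $|w(ac)-w(bc)|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item (1) holds because $v$ is primitive and $\pm v\notin abc$. Item (2)
holds because $a,b,c$ is a basis. For (3), observe that
$\alpha\,\pi a+\beta\,\pi b+\gamma\,\pi c=0$ is, up to a factor, the only
linear relation among the three projections. Thus $\pi c$ is a
nonnegative combination of $\pi a$ and $\pi b$ exactly when
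$\gamma\neq0$, $\alpha\gamma\leq0$ and $\beta\gamma\leq0$. By (1) this is
equivalent to $\alpha\beta\geq0$. Item (4) follows from the definitions
and from (2) and (3).
\end{proof}

\begin{proposition}\label{finite}
A sequence of bisections of a $v$-fan is finite if the projections of the
new vertices stay in a finite set.
\end{proposition}
\begin{proof}
Otherwise take an infinite chain $\sigma_0\supset\sigma_1\supset\cdots$
as in \ref{bisections}\,(\ref{koenig}). Choose a linear function $\lambda$
on $\R^2$ that is positive on $\pi(\sigma_0)\setminus\{0\}$. The sum of
$\lambda\circ\pi$ over the vertices of $\sigma_i$ increases strictly with
$i$, but it takes only finitely many values.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The common refinement theorem}\label{theorem}

For $k\geq1$ consider the following statement.

\medskip
\noindent$\mathrm S(k)$:\quad\emph{Any two $v$-fans of weight at most $k$
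with the same support are joinable.}
\medskip

The support is not assumed to be convex or connected, since the
induction will delete triangles. Sections \ref{ladders},
\ref{matchingsec} and \ref{peelingsec} prove the next three lemmas.

\begin{lemma}[ladder lemma]\label{ladder}
$\mathrm S(1)$ holds.
\end{lemma}

\begin{lemma}[matching lemma]\label{matching}
Let $k\geq2$, and let $\Delta_1,\Delta_2$ be $v$-fans of weight at most
$k$ with the same support. There are $\Delta_1'\geq\Delta_1$ and
$\Delta_2'\geq\Delta_2$, both of weight at most $k$, that have the same
edges of weight $k$.
\end{lemma}

\begin{lemma}[peeling lemma]\label{peeling}
Let $k\geq2$ and assume $\mathrm S(k-1)$. Then any two $v$-fans of weight
at most $k$, with the same support and the same edges of weight $k$, are
joinable.
\end{lemma}

Together they give $\mathrm S(k)$ for every $k$. So any two $v$-fans with
the same support are joinable, and it remains to glue.

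\begin{theorem}[Common Refinement Theorem]\label{main}
Any two fans in $\R^n$ of dimension at most three with the same support
are joinable.
\end{theorem}
\begin{proof}
First suppose that the support is a single cone $\sigma$. If
$\dim\sigma\leq2$, apply \ref{classical}\,(\ref{farey}). If $\sigma=abc$,
identify $\Z a+\Z b+\Z c$ with $\Z^3$ and take $v=a-b$. Both fans are
then $v$-fans, hence joinable.

In general, by \ref{classical}\,(\ref{dcp}) we may assume that the two
fans $\Delta_1,\Delta_2$ subdivide one fan $\Delta$. Let
$\sigma_1,\dots,\sigma_m$ be the maximal cones of $\Delta$, and suppose
that $\Delta_1,\Delta_2$ already agree on $\sigma_1,\dots,\sigma_{j-1}$.
By the first paragraph, $\Delta_1|_{\sigma_j}$ and $\Delta_2|_{\sigma_j}$
can be bisected to the same fan. Perform these bisections in $\Delta_1$
and $\Delta_2$.

The resulting fans agree on $\sigma_j$. If $\sigma\subset\sigma_i$,
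$i<j$, was a common cone before this step, then $\sigma\cap\sigma_j$ is a
face of $\sigma$, because $\sigma_i\cap\sigma_j$ is a face of $\sigma_i$.
By \ref{bisections}\,(\ref{extension}), $\sigma$ receives the same
subdivision in both fans. So they agree on $\sigma_1,\dots,\sigma_j$.
After $m$ steps they are equal.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fans of weight one}\label{ladders}

\begin{definition}
Let $x,y,v$ be a basis of $\Z^3$, and put $x_i=x+iv$, $y_j=y+jv$. The
edges $x_iy_j$ are called \emph{rungs}. Consider rungs $e_0,\dots,e_m$,
$m\geq1$, each obtained from the previous one by raising either $i$ or
$j$ by $1$. Consecutive rungs span triangles, and the fan generated by
these triangles is a \emph{ladder} over $(x,y)$. Its \emph{word} has as
$t$-th letter $X$ or $Y$, according to whether $i$ or $j$ is raised
between $e_{t-1}$ and $e_t$.
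\end{definition}

\begin{proposition}\label{twoladders}
Two ladders with the same first rung and the same last rung can be carried
to the same fan by bisecting only nonvertical edges.
\end{proposition}
\begin{proof}
The two words have equally many letters $X$, and equally many letters
$Y$. Let $D$ be the number of pairs $(r,s)$ such that the $r$-th $X$ and
the $s$-th $Y$ occur in opposite orders in the two words. This number is
symmetric in $X$ and $Y$. If $p_r$ and $p_r'$ count the letters $Y$ that
precede the $r$-th $X$ in the two words, then
$$
D=\sum_r|p_r-p_r'| .
$$
We use induction on $D$, for all bases $x,y,v$ at once. If $D=0$ the
ladders are equal. Let $D>0$.

Take one of the ladders and bisect each of its rungs once. For every $t$
we may prescribe which of $e_{t-1},e_t$ is bisected first, since any
orientation of a path extends to a linear order of its vertices. Let $z_t$
be the new vertex on $e_t$, so that $z_t=z_0+tv$.

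Consider a triangle with letter $X$, lying between $e_{t-1}=x_iy_j$ and
$e_t=x_{i+1}y_j$. It is replaced by
$$
\begin{array}{llll}
x_ix_{i+1}z_{t-1}, & x_{i+1}z_{t-1}z_t, & z_{t-1}z_ty_j
   &\quad\text{if $e_{t-1}$ is bisected first},\\[2pt]
x_iz_{t-1}z_t, & x_ix_{i+1}z_t, & z_{t-1}z_ty_j
   &\quad\text{if $e_t$ is bisected first}.
\end{array}
$$
Triangles with letter $Y$ behave symmetrically. The result is therefore
the union of a ladder over $(x,z_0)$ and a ladder over $(z_0,y)$, which
share only vertical edges. Write $Z$ for a step from $z_{t-1}$ to $z_t$.
The words of the new ladders come from the old word by the substitutions
$$
\begin{array}{lll}
\text{over }(x,z_0):\quad & X\mapsto XZ\text{ or }ZX,\quad & Y\mapsto Z,\\[2pt]
\text{over }(z_0,y): & X\mapsto Z, & Y\mapsto YZ\text{ or }ZY,
\end{array}
$$
and the choice is free at each occurrence of a let\-ter.

Over $(x,z_0)$, the $r$-th $X$ is preceded by $p_r+r-1+\varepsilon_r$
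letters $Z$, where $\varepsilon_r\in\{0,1\}$ records the choice. Treat
the second ladder likewise, with choices $\varepsilon_r'$. Put
$\varepsilon_r=1$ exactly when $p_r<p_r'$, and $\varepsilon_r'=1$ exactly
when $p_r'<p_r$. Every nonzero term $|p_r-p_r'|$ then drops by one, and
the zero terms stay zero. So the two ladders over $(x,z_0)$ have a
smaller value of $D$. The choices at the letters $Y$ are still available,
and we use them in the same way to lower $D$ over $(z_0,y)$.

In each of the two new pairs the ladders have the same end rungs, namely
halves of $e_0$ and $e_m$. Apply the induction hypothesis to both pairs.
The two applications do not interfere, as no vertical edge is bisected.
\end{proof}

\begin{proof}[Proof of the ladder lemma \ref{ladder}]
Let $\Delta_1,\Delta_2$ be $v$-fans of weight at most $1$ with the same
support. Each vertex lies on a nonvertical edge, which has weight $1$.
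So the projections of the vertices are primitive, and nonvertical edges
project onto regular cones. By \ref{classical}\,(\ref{dcp}), applied to
the fan of the four quadrants, there is a fan $\Phi$ with support $\R^2$
that has all these projections among its vertices.

Call an edge $ab$ \emph{wide} if a vertex of $\Phi$ lies in the interior
of its shadow. Then $\Phi$ induces a nontrivial subdivision of that
shadow, so $\pi(a+b)$ is a vertex of $\Phi$ by
\ref{classical}\,(\ref{farey}). A longest wide edge is long in every
triangle containing it. Indeed, a long edge of such a triangle is also
wide.

In each fan, bisect a longest wide edge as long as there is one. By
\ref{triangle}\,(4) the weight stays at most $1$. All vertices keep
projecting to vertices of $\Phi$, so the process stops by \ref{finite}.

Now the shadow of each triangle is an edge of $\Phi$. Fix such an edge,
and lift its vertices to $x,y\in\Z^3$. A triangle with this shadow has its
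vertices among the $x_i$ and $y_j$. By regularity it is
$x_ix_{i+1}y_j$ or $x_iy_jy_{j+1}$ for some $i,j$. Two such triangles meet
over the interior of the shadow only along a common rung. Hence these
triangles fall into ladders, one for each connected component of the
part of the support that lies over the interior of the shadow.

The components, and with them the end rungs of the ladders, depend only
on the support. Thus the ladders of $\Delta_1$ and $\Delta_2$ are paired
off as in \ref{twoladders}. Bisecting a nonvertical edge inside one
ladder affects no triangle outside it. Applying \ref{twoladders} to each
pair finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The matching lemma}\label{matchingsec}

In this section and the next, $k\geq2$ is fixed. An edge is \emph{heavy}
if it has weight $k$, and \emph{light} if it has smaller weight. The
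hypothesis $k\geq2$ enters through the following remark.

\begin{remark}\label{tie}
Let $ab$ be long in a triangle $abc$ of a $v$-fan of weight at most $k$.
By \ref{triangle}\,(4), bisecting $ab$ makes a light cut in $abc$ unless
one of $ac,bc$ is heavy and the other is vertical. In this exceptional
case the cut is heavy. Moreover $ab$ is light, because the three weights
have no common divisor, and $ab$ has the same length as the heavy edge.
\end{remark}

We first insert a prescribed plane of weight $k$ into a fan, keeping
control of all the heavy edges that appear. Let $Q$ be a convex subset of
the affine plane $\{\varphi\in(\R^3)^*\mid\varphi(v)=k\}$. Say that a
$v$-fan is \emph{$Q$-bounded} if it has weight at most $k$ and the forms
of all its heavy edges lie in $Q$.

\begin{proposition}\label{slicing}
Let $\Delta$ be $Q$-bounded, and let $\varphi\in Q$ be a primitive form.
There is a $Q$-bounded $\Delta'\geq\Delta$ in which no edge crosses
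$\varphi$.
\end{proposition}
\begin{proof}
In this proof, \emph{crossing} refers to $\varphi$. As long as there are
crossing edges, we bisect one of them by the following rules.
\begin{itemize}
\item[(R1)] If there is a vertical crossing edge at whose vertices the
values of $\varphi$ are not $1$ and $-1$, bisect such an edge.
\item[(R2)] Otherwise bisect a crossing edge of maximal length, choosing a
heavy one if there is a heavy one of that length.
\end{itemize}

\medskip
\noindent\emph{The fan stays $Q$-bounded.}
Halves inherit their weight and form, so we need only examine cuts. Let
$ab$ be the bisected edge and $abc$ a triangle containing it, with
$$
\varphi(a)=p>0,\qquad\varphi(b)=-q<0,\qquad\varphi(c)=r,\qquad
v=\alpha a+\beta b+\gamma c .
$$
Then
\begin{equation}\label{pairing}
k=\alpha p-\beta q+\gamma r .
\end{equation}
The cut lies in the kernel of $\psi=a^*-b^*$ and has weight
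$|\alpha-\beta|$. We show that either it is light, or $\psi\in Q$.

\smallskip
\emph{Case 1: $\gamma=0$.} Here $\alpha\beta<0$, and \eqref{pairing}
forces $\alpha>0>\beta$. If (R1) was used, then $(p,q)\neq(1,1)$, so
$\alpha-\beta<k$. If (R2) was used, then $p=q=1$. Also $r=0$, for
otherwise one of the nonvertical edges $ac,bc$ would be a longer crossing
edge. Hence $\psi=\varphi$.

\smallskip
In the remaining cases $ab$ is not vertical, so (R2) was used.

\smallskip
\emph{Case 2: $\gamma\neq0$ and $\alpha\beta<0$.} The edge $ab$ is not
long, so the long edge of $abc$ is not crossing. If $\gamma$ has the sign
of $\alpha$, the long edge is $ac$, and so $r\geq0$. If $\gamma$ has the
sign of $\beta$, the long edge is $bc$, and so $r\leq0$. In both cases
$\gamma r$ is zero or has the sign of $\alpha$. The term $-\beta q$ also
has the sign of $\alpha$. By \eqref{pairing}, therefore,
$\alpha>0>\beta$ and
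$$
k\geq\alpha p-\beta q\geq\alpha-\beta .
$$
Equality throughout requires $r=0$ and $p=q=1$, that is, $\psi=\varphi$.

\smallskip
\emph{Case 3: $\alpha\beta\geq0$.} The edge $ab$ is long. By \ref{tie} the
cut is light unless $\{|\alpha|,|\beta|\}=\{0,k\}$. Replacing
$(v,\varphi,Q,a,b)$ by $(-v,-\varphi,-Q,b,a)$ if necessary, assume that
$\alpha=0$ and $|\beta|=k$. Then $\beta\gamma<0$, the edge $ab$ is light,
and $ac$ is a heavy edge of the same length.

If $r<0$, then $ac$ is crossing, and (R2) would not have chosen $ab$. If
$r>0$, then $-\beta q$ and $\gamma r$ have the same sign, so their sum
exceeds $k$ in absolute value, contrary to \eqref{pairing}. Thus $r=0$,
and \eqref{pairing} gives $\beta=-k$ and $q=1$. We conclude that
$\varphi=pa^*-b^*$, and that the form of the heavy edge $ac$ is $-b^*$.
Both forms belong to $Q$. Since $\psi=a^*-b^*$ lies on the segment
between them, $\psi\in Q$.

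\medskip
\noindent\emph{The process stops.}
Suppose not, and take an infinite chain of triangles as in
\ref{bisections}\,(\ref{koenig}). We may discard finitely many of its
terms whenever convenient.

Consider the maximum of $|\varphi|$ over the three vertices. Only crossing
edges are bisected, so at each new vertex $|\varphi|$ is strictly below
the previous maximum. The maximum is therefore eventually constant, and
from then on no new vertex attains it. Hence some vertex $a$ is
eventually never replaced.

Denote the other two vertices, as they vary along the chain, by $b$ and
$c$, and write $v=\alpha a+\beta b+\gamma c$. We have
$(\beta,\gamma)\neq(0,0)$ and $|\beta|,|\gamma|\leq k$. The possible steps
act as follows.
$$
\begin{array}{ll}
b\mapsto b+a\ \text{ or }\ c\mapsto c+a:\quad
   &(\beta,\gamma)\text{ is unchanged},\\[2pt]
b\mapsto b+c: &(\beta,\gamma)\mapsto(\beta,\gamma-\beta),\\[2pt]
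c\mapsto c+b: &(\beta,\gamma)\mapsto(\beta-\gamma,\gamma).
\end{array}
$$
Consider a step that changes $(\beta,\gamma)$. If $\beta\gamma<0$, it
preserves this inequality and increases $|\beta|+|\gamma|$. If
$\beta\gamma\geq0$, it either makes the product negative or decreases
$|\beta|+|\gamma|$. Since $|\beta|+|\gamma|\leq2k$, the pair
$(\beta,\gamma)$ is eventually constant.

From then on, $b\mapsto b+c$ occurs only if $\beta=0$, and
$c\mapsto c+b$ only if $\gamma=0$. By symmetry assume $\gamma\neq0$. Then
$c$ changes only by $c\mapsto c+a$. This requires $\varphi(c)$ and
$\varphi(a)$ to have opposite signs, so it happens only finitely often.
Thus $c$ too is eventually never replaced.

Every further step adds to $b$ one of $a,c$, at which $\varphi$ has the
sign opposite to that of $\varphi(b)$. This can go on forever only if
$\varphi(a)\varphi(c)<0$ and both kinds of step occur. In particular
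$\beta=0$. So $ac$ is a vertical crossing edge, while the bisected edges
$ab$ and $bc$ are not vertical. They are chosen by (R2), whence
$\{\varphi(a),\varphi(c)\}=\{1,-1\}$. But then $|\varphi(b)|$ decreases at
every step, a contradiction.
\end{proof}

Next we shorten edges without creating new heavy ones, other than halves.
The heavy edges of $\Delta$ and their faces form a fan $\Gamma(\Delta)$ of
dimension at most two. For such a fan $\Gamma$ and $\varepsilon>0$, let
$\Gamma^\varepsilon$ be obtained by bisecting edges of length greater than
$\varepsilon$ until none is left. Bisections of different edges of
$\Gamma$ do not interact, so the order is irrelevant. The next proof
shows in particular that this process is finite.

\begin{proposition}\label{shortening}
Let $\Delta$ be a $v$-fan of weight at most $k$, and let $\varepsilon>0$.
There is $\Delta'\geq\Delta$ of weight at most $k$, with all edges of
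length at most $\varepsilon$, such that
$\Gamma(\Delta')=\Gamma(\Delta)^\varepsilon$.
\end{proposition}
\begin{proof}
While there are edges of length greater than $\varepsilon$, bisect an
edge of maximal length, choosing a heavy one if there is a heavy one of
that length. The chosen edge is long in every triangle containing it.
The preference for heavy edges excludes the exceptional case of
\ref{tie}. Hence all cuts are light.

Let $\theta$ be the largest length of an edge of $\Delta$; it is less
than a straight angle. Each bisected edge $ab$ has length in
$(\varepsilon,\theta]$ and weight at most $k$. By \eqref{sine}, the
nonzero lattice vectors $\pi a,\pi b$ stay in a bounded set. So the
process stops, by \ref{finite}.

Only edges of length greater than $\varepsilon$ have been bisected, none
remains, and no cut is heavy. Thus
$\Gamma(\Delta')=\Gamma(\Delta)^\varepsilon$.
\end{proof}

\begin{proof}[Proof of the matching lemma \ref{matching}]
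Let $Q$ be the convex hull of the forms of the heavy edges of $\Delta_1$
and $\Delta_2$. It contains finitely many primitive forms. Apply
\ref{slicing} to each fan and to each of these forms in turn. By
\ref{fans}\,(\ref{crossing}), later steps preserve what earlier ones have
achieved. So we may assume that both fans are $Q$-bounded and that no
edge of either crosses a primitive form in $Q$.

Let $e$ be a heavy edge of $\Delta_1$, with form $\varphi\in Q$. Then
$e\subset|\Delta_2|\cap\ker\varphi$. This set is a union of cones of
$\Delta_2$ of dimension at most two, and all the edges among them are
heavy. Hence $e$ is covered by heavy edges of $\Delta_2$. By symmetry,
$\Gamma_1=\Gamma(\Delta_1)$ and $\Gamma_2=\Gamma(\Delta_2)$ have the same
support.

By \ref{classical}\,(\ref{farey}) there is a fan $\Gamma$ with
$\Gamma_1\leq\Gamma$ and $\Gamma_2\leq\Gamma$. Choose $\varepsilon>0$
smaller than the length of every edge of $\Gamma$. All the edges bisected
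on the way from $\Gamma_i$ to $\Gamma$ are longer than $\varepsilon$.
Therefore
$\Gamma_1^\varepsilon=\Gamma^\varepsilon=\Gamma_2^\varepsilon$. Apply
\ref{shortening}, with this $\varepsilon$, to both fans.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The peeling lemma}\label{peelingsec}

A triangle in which a heavy edge is long is almost determined by that
edge and by the side on which it lies.

\begin{proposition}\label{rigid}
Let $\Delta_1,\Delta_2$ be $v$-fans of weight at most $k$, with the same
support and the same heavy edges. Suppose that the heavy edge $ab$ is long
in every triangle of either fan that contains it. Then the two fans have
the same triangles containing $ab$.
\end{proposition}
\begin{proof}
Near a relative interior point of $ab$, the support is the union of the
triangles containing $ab$. So, given $abc\in\Delta_1$, there is
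$abc'\in\Delta_2$ on the same side of $ab$, and conversely. Both triples
are bases of $\Z^3$, whence $c'=c+ia+jb$ with $i,j\in\Z$. For a suitable
sign we have
$$
\pm v=\alpha a+\beta b-kc=(\alpha+ik)\,a+(\beta+jk)\,b-kc' .
$$
Since $ab$ is long in both triangles, \ref{triangle} shows that
$\alpha$, $\beta$, $\alpha+ik$ and $\beta+jk$ all lie in $[0,k]$.

Suppose that $c'\neq c$. Exchanging $a$ with $b$, and the two fans, if
necessary, we may assume $i>0$. Then $\alpha=0$ and $i=1$. As $v$ is
primitive, $\beta$ is prime to $k$. So $0<\beta<k$, and therefore $j=0$.
Thus $c'=a+c$, and the edge $bc'$ of $\Delta_2$ has weight $k$. By
hypothesis $bc'$ is also an edge of $\Delta_1$. This is impossible,
because $a+c$ lies in the relative interior of the edge $ac$ of
$\Delta_1$.
\end{proof}

\begin{proof}[Proof of the peeling lemma \ref{peeling}]
We use induction on the number of heavy edges of $\Delta_1$ and
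$\Delta_2$. If there are none, $\mathrm S(k-1)$ applies.

Otherwise let $ab$ be a longest heavy edge. Apply \ref{shortening} to both
fans, with $\varepsilon=\ell(ab)$. This leaves the heavy edges unchanged,
and afterwards no edge of either fan is longer than $ab$. So $ab$ is long
in every triangle containing it. By \ref{rigid} these triangles are the
same in both fans.

Let $\Lambda_i$ be the subfan of $\Delta_i$ generated by the triangles
that do not contain $ab$. The $v$-fans $\Lambda_1,\Lambda_2$ have the same
support, namely the closure of what is left after deleting the common
triangles at $ab$. Their heavy edges are the old heavy edges lying in
this support, and $ab$ is not among them. By the induction hypothesis
there is a fan $\Lambda$ with $\Lambda_1\leq\Lambda$ and
$\Lambda_2\leq\Lambda$.

Before transferring these bisections to $\Delta_1$ and $\Delta_2$, we
prepare the deleted triangles. In both fans bisect $ab$, with new vertex
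$m=a+b$. Then bisect the cut $mc$ in each triangle $abc$, with new vertex
$s=a+b+c$. This leaves $\Lambda_i$ untouched, and replaces $abc$ by the
four triangles
$$
ams,\qquad mbs,\qquad acs,\qquad bcs .
$$
Since $s\notin|\Lambda_i|$, each of them has at most one edge in
$\Lambda_i$. Such an edge belongs to $\Lambda_1$ if and only if it
belongs to $\Lambda_2$, as the supports are equal.

Now perform in the whole $i$-th fan the bisections leading from
$\Lambda_i$ to $\Lambda$. On $|\Lambda|$ both results equal $\Lambda$. On
the remaining triangles they agree by
\ref{bisections}\,(\ref{extension}).
\end{proof}

This completes the proof of theorem \ref{main}.

\begin{remark}
The proof is constructive. It uses that shadows lie in a plane, so that
every triangle has an edge carrying its whole shadow. For cones of higher
dimension projected along a vector this fails.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
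\section{Schauder bases and covers of the prime spectrum}\label{schauder}

\begin{definition}
Let $g\neq h$ be members of a Schauder basis, with $g\wedge h\neq0$.
\emph{Starring} at $g,h$ replaces them by the three elements $g\ominus h$,
$g\wedge h$ and $h\ominus g$.
\end{definition}

\begin{block}{\bf Starring is bisection.}\label{starring}
Two distinct hats $h_a,h_b\in H(\Delta)$ have nonzero meet exactly when
$ab$ is an edge of $\Delta$. For $\xi\geq\zeta\geq0$ we have
$\xi a+\zeta b=(\xi-\zeta)a+\zeta(a+b)$, and symmetrically for
$\zeta\geq\xi$. So, after $ab$ is bisected, the hats at $a$, $a+b$ and $b$
are $h_a\ominus h_b$, $h_a\wedge h_b$ and $h_b\ominus h_a$. The other hats
do not change.

By \ref{mvfacts}\,(\ref{spectrum}), the maximal cones of $\Delta$
determine a finite open cover of the prime spectrum. Starring at
$h_a,h_b$ replaces each member $W$ whose cone contains $ab$ by
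$W\cap W_{h_a\ominus h_b}$ and $W\cap W_{h_b\ominus h_a}$. These two sets
cover $W$ because the stalks of the structure sheaf are mv-chains.
\end{block}

\begin{theorem}\label{bases}
In a finitely presented mv-algebra of dimension at most two, any two
Schauder bases can be carried to the same basis by finitely many
starrings. In particular this holds in the free mv-algebra on two
generators.
\end{theorem}
\begin{proof}
By \ref{mvfacts}\,(\ref{zhomeo}) we may take the algebra to be $\M(P)$,
with the bases $H(\Delta_1)$ and
$\{h\circ\eta\mid h\in H(\Delta_2)\}$. Here $\eta:P\to Q$ is a
$\Z$-homeomorphism, $|\Delta_1|=P^\uparrow$ and $|\Delta_2|=Q^\uparrow$.
Extend $\eta$ homogeneously to $P^\uparrow\to Q^\uparrow$. It and its
inverse are piecewise linear with integer coefficients, so $\eta$ is a
bijection on integer points.

Apply \ref{classical}\,(\ref{dcp}) to $\Delta_2$ and to the differences of
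the linear pieces of the coordinates of $\eta^{-1}$. After the
corresponding starrings, $\eta^{-1}$ is linear on every cone $\sigma$ of
$\Delta_2$. The integer points of $\eta^{-1}(\sigma)$ are then the
nonnegative integer combinations of the images of the vertices of
$\sigma$. So $\eta^{-1}(\sigma)$ is a regular cone with these vertices.

Hence $\eta^{-1}(\Delta_2)$ is a fan with support $P^\uparrow$, and the
second basis is $H(\eta^{-1}(\Delta_2))$. As $\dim P^\uparrow\leq3$,
theorem \ref{main} and \ref{starring} give the result.
\end{proof}

To a fan with support $P^\uparrow$ attach its abstract simplicial
complex, with each vertex labelled by its last coordinate. On this
\emph{labelled complex}, a bisection subdivides an edge and labels the new
vertex with the sum of the labels at its ends.

\begin{corollary}
Let $P,Q$ be rational polyhedra of dimension at most two, with given
unimodular triangulations. Then $\M(P)\cong\M(Q)$ if and only if the two
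labelled complexes become isomorphic after finitely many bisections of
each.
\end{corollary}
\begin{proof}
An isomorphism of labelled complexes extends, linearly on cones, to a
map $P^\uparrow\to Q^\uparrow$ that preserves the last coordinate. By
regularity its pieces, and those of its inverse, can be given integer
coefficients. So it restricts to a $\Z$-homeomorphism. The converse is
contained in the proof of \ref{bases}, since $\eta$ preserves the last
coordinate.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The strong factorization theorem}\label{strong}

Bisections alone may have to alter cones on which the two fans already
agree. If triangles may also be blown up, this can be avoided.

\begin{proposition}\label{relative}
Let $\Delta_1,\Delta_2$ be fans of dimension at most three with the same
support, and put $\Delta_0=\Delta_1\cap\Delta_2$. There is a fan that is
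obtained from each $\Delta_i$ by blow-ups and contains $\Delta_0$.
\end{proposition}
\begin{proof}
Call the edges of $\Delta_0$ \emph{protected}. We never blow up a cone of
$\Delta_0$, so all cones of $\Delta_0$ survive. At any stage, a
\emph{collar} is a triangle outside $\Delta_0$ that has a protected edge.

In each fan, blow up all triangles outside $\Delta_0$. Each collar is now
a triangle $abg$ whose only protected edge is $ab$. Blow up these collars
as well. The new collar $abc$ has $c$ in the interior of $abg$. Bisecting
$ac$ or $bc$ replaces $c$ by $c+a$ or $c+b$, and changes nothing outside
the interior of $abg$. By repeating this we can replace $c$ by
$c+ia+jb$, for any $i,j\geq0$, independently for each collar.

The support near a relative interior point of a protected edge $ab$ is
the same for both fans. This pairs off their collars at $ab$. Paired
collars $abc$ and $abc'$ span the same subspace and lie on the same side
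of $ab$, so $c'-c\in\Z a+\Z b$. We can therefore make all paired collars
equal.

Let $\Lambda_i$ consist of the cones of the $i$-th fan that have no
protected edge. The cones outside $\Lambda_i$ are now common to the two
fans, so $|\Lambda_1|=|\Lambda_2|$. By theorem \ref{main} there is
$\Lambda$ with $\Lambda_1\leq\Lambda$ and $\Lambda_2\leq\Lambda$. Blow up
every collar once more, in both fans. After this, every cone outside
$\Lambda_i$ has at most one edge in $\Lambda_i$. Performing the
bisections from $\Lambda_i$ to $\Lambda$ now gives the same fan on both
sides, by \ref{bisections}\,(\ref{extension}).
\end{proof}

A fan $\Delta$ in $\R^3$ defines a nonsingular toric threefold
$X(\Delta)$. Blowing up an edge or a triangle of $\Delta$ amounts to
blowing up the corresponding invariant curve or fixed point \cite{O2}.
Theorem \ref{main} and proposition \ref{relative} thus read as follows.

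\begin{theorem}[Oda's conjecture for threefolds]\label{oda}
Let $\Delta_1,\Delta_2$ be fans in $\R^3$ with the same support. There is
a nonsingular toric threefold that is obtained from each of
$X(\Delta_1)$ and $X(\Delta_2)$, compatibly with the identification of
their tori, by a sequence of blow-ups of nonsingular invariant curves.
If blow-ups of fixed points are also allowed, all centers can be chosen
disjoint from the common open subset $X(\Delta_1\cap\Delta_2)$.
\qed
\end{theorem}

To pass to arbitrary threefolds we quote three results. The ground field
is algebraically closed of characteristic zero. A \emph{smooth
modification} means a finite composition of blow-ups of points and
nonsingular curves.

\begin{fact}[Hironaka \cite{Hi}]\label{hironaka}
A birational map $X\dashrightarrow Y$ of nonsingular projective threefolds
becomes a morphism after a smooth modification of $X$.
\end{fact}

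\begin{fact}[Cutkosky \cite{Cu}]\label{cutkosky}
Let $X\to Y$ be a birational morphism of nonsingular projective
threefolds. There are smooth modifications $X_1\to X$ and $Y_1\to Y$, and
a simple normal crossings divisor $D$ on $Y_1$, with the following
properties. The induced map $f:X_1\to Y_1$ is a morphism, $f^{-1}(D)$ is a
simple normal crossings divisor, and $f$ is toroidal with respect to
these divisors.
\end{fact}

\begin{fact}[{\cite[chapter II]{KKMS}; see also \cite[section 1]{AKMW}}]
\label{kkms}
The strata of $(Y_1,D)$ correspond to the cones of a finite complex $C$ of
regular cones, of dimension at most three, in which each cone is
embedded. Proper birational toroidal morphisms to $(Y_1,D)$, from
nonsingular varieties with simple normal crossings boundary, correspond
to regular subdivisions of $C$. Blowing up a cone of such a subdivision
corresponds to blowing up the closure of its stratum, which is
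nonsingular.
\end{fact}

That toroidalization reduces the next theorem to Oda's conjecture was
pointed out by Cutkosky \cite{Cu}.

\begin{theorem}[Strong factorization for threefolds]\label{threefolds}
Let $\phi:X\dashrightarrow Y$ be a birational map between nonsingular
projective threefolds over an algebraically closed field of
characteristic zero. There are a nonsingular projective threefold $Z$ and
morphisms $f_X:Z\to X$ and $f_Y:Z\to Y$, each a composition of blow-ups of
points and nonsingular curves, such that $\phi=f_Y\circ f_X^{-1}$.
\end{theorem}
\begin{proof}
By \ref{hironaka} and \ref{cutkosky} we may assume that $\phi$ is a
toroidal morphism. By \ref{kkms} it is given by a regular subdivision
$C'$ of the complex $C$ of $Y$. It suffices to carry $C$ and $C'$ to the
same complex by blow-ups.

The complex $C$ need not be a fan, since two of its cones may have the
same vertices. Blow up its triangles and then its original edges. The
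result is the barycentric subdivision $B$ of $C$, whose cones are
determined by their vertices. Sending these vertices to the members of a
basis of some $\Z^n$ identifies $B$ with a fan.

Inside a cone $\sigma$ of $C$, the subdivision $B$ is cut out by the
differences of the coordinates of $\sigma$. Apply
\ref{classical}\,(\ref{dcp}) to $C'|_\sigma$ and these forms, for one cone
$\sigma$ after another, performing each bisection in the whole complex.
We reach a complex $C''$ that subdivides $B$. Then $B$ and $C''$ are fans
in $\R^n$ of dimension at most three with the same support. They are
joinable by theorem \ref{main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix. Two classical facts on fans}

We prove the statements in \ref{classical}. The first is due to De Concini
and Procesi \cite{DCP}, and the second is the familiar property of Farey
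mediants.

\begin{proof}[Proof of \ref{classical}\,(\ref{dcp})]
By \ref{fans}\,(\ref{crossing}) it is enough to treat one form $\varphi$.
The \emph{spread} of a crossing edge $ab$ is
$|\varphi(a)|+|\varphi(b)|$. Bisect a crossing edge $ab$ of maximal
spread, with $\varphi(a)>0>\varphi(b)$, and put $m=a+b$. By symmetry
assume $\varphi(m)\geq0$. Every new edge has the form $mc$. If it is
crossing, then $\varphi(c)<0$. So $ac$ was a crossing edge, and its spread
is larger than that of $mc$, because $\varphi(m)<\varphi(a)$. Thus either
the maximal spread decreases, or the number of edges attaining it does.
The process stops.

For the consequence, describe each cone of $\Delta_1$ by finitely many
inequalities $\varphi\geq0$, and bisect $\Delta_2$ until no edge crosses
any of these forms. A cone of the resulting fan lies in any cone of
$\Delta_1$ that meets its relative interior.
\end{proof}

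\begin{proof}[Proof of \ref{classical}\,(\ref{farey})]
Suppose that $a+b$ is not a vertex of a subdivision of $ab$. Then it lies
in the relative interior of an edge $pq$ of the subdivision, so
$a+b=ip+jq$ with integers $i,j\geq1$. Both $p$ and $q$ are nonzero
combinations of $a,b$ with nonnegative integer coefficients. This forces
$\{p,q\}=\{a,b\}$, and the subdivision is trivial.

By induction on the number of edges, every subdivision of an edge is
therefore obtained by bisections. The same follows for every subdivision
of a fan of dimension at most two. Together with
\ref{classical}\,(\ref{dcp}), this shows that two such fans with the same
support are joinable.
\end{proof}

\end{document}
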